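\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs,cite}

\newcommand{\dom}{\mathop{\boldsymbol d}}
\newcommand{\ran}{\mathop{\boldsymbol r}}
\newcommand{\inv}{^{-1}}
\newcommand{\skel}[1]{^{(#1)}}
\newcommand{\G}{\mathscr G}
\newcommand{\Hh}{\mathscr H}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
{\theoremstyle{remark}\newtheorem{Rmk}[Thm]{Remark}}
\numberwithin{equation}{section}

\title{Polycyclic subshifts are determined by their groupoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{\'etale groupoids, groupoid algebras, Morita equivalence, polycyclic groups, $p$-curvature}
\subjclass[2020]{16S99, 16D90, 16E40, 22A22, 37B10}

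\begin{document}

\begin{abstract}
Morita equivalent ample groupoids are known to have Morita equivalent algebras. We prove a converse that makes no assumption about diagonals, gradings or involutions. Let $\Hh$ be the groupoid of a free minimal subshift over an orientable poly-$\Z$ group, such as a lattice in a simply connected solvable Lie group, and let $\Bbbk$ be a field of characteristic zero. If $\G$ is any principal ample groupoid, then $\Bbbk\G$ is Morita equivalent (respectively, isomorphic) to $\Bbbk\Hh$ if and only if $\G$ is Morita equivalent (respectively, isomorphic) to $\Hh$. As a consequence, the skew group ring of such a subshift determines it up to continuous orbit equivalence among all free Cantor actions of all groups.
\end{abstract}

\maketitle

\section{Introduction}
The algebra $\Bbbk\G$ of an ample groupoid $\G$ was introduced in~\cite{St10} and~\cite{CFST}. Steinberg~\cite{St14} identified its unitary modules with the sheaves of $\Bbbk$-modules over $\G$. He deduced that Morita equivalence passes from groupoids to their algebras, which Clark and Sims~\cite{CS} had shown for Hausdorff groupoids. It is natural to ask when the converse holds, that is, when the module category remembers the groupoid.

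The general reconstruction theorems require more data than the ring. Ara, Bosa, Hazrat and Sims~\cite{ABHS}, Carlsen and Rout~\cite{CR} and Steinberg~\cite{St19} recover $\G$, under hypotheses on the isotropy, from $\Bbbk\G$ together with its diagonal subalgebra. For Leavitt path algebras of finite essential graphs, Bilich and Dor-On~\cite{BD} have recently dispensed with the diagonal, but they keep the $\Z$-grading; see~\cite{CH} for the ungraded problem. For $C^*$-algebras some extra datum is indispensable. The crossed product of a Cantor minimal $\Z$-system depends only on its strong orbit equivalence class~\cite{GPS}, and a single class contains subshifts of every finite entropy~\cite{Sugisaki}.

We show here that the ring alone suffices for a large class of groupoids. Let $\Lambda$ be a poly-$\Z$ group that is orientable as a Poincar\'e duality group. Examples are the finitely generated torsion-free nilpotent groups, the groups $\Z^n\rtimes_M\Z$ with $M\in SL_n(\Z)$ and all lattices in simply connected solvable Lie groups. Every polycyclic-by-finite group has such a subgroup of finite index. Let $Y$ be a free minimal $\Lambda$-subshift and $\Bbbk$ a field of characteristic zero. Our main result, Theorem~\ref{t:main}, says that a principal ample groupoid whose algebra is Morita equivalent to $\Bbbk(\Lambda\ltimes Y)$ must be Morita equivalent to $\Lambda\ltimes Y$, and likewise for isomorphism. Nothing is assumed of the unknown groupoid except that it is principal, and $\Lambda$ may have exponential growth.

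The proof rebuilds the $\Lambda$-grading, one abelian layer at a time. A homomorphism to $\Z$ gives a derivation, and derivations can be transported along a Morita equivalence. Using Poincar\'e duality and the maximum condition on subgroups, we show that the transported derivation kills the unknown diagonal after an inner correction. It must then be integrated to a grading. For this we prove an algebraicity theorem for connections on equivalence bimodules, which does not depend on the group. Its proof plays divisibility coming from $p$-curvature~\cite{Katz} against an archimedean estimate, a strategy borrowed from work on Grothendieck's $p$-curvature conjecture~\cite{CC,Bost}. Hochschild homology was used earlier to tell groupoid algebras apart by Ara and Corti\~nas~\cite{AC}, and its relation to groupoid homology is studied in~\cite{ACM}.

Our methods do not cover positive characteristic or non-expansive actions. Nor do they apply to groupoids with isotropy, so they say nothing about the classification of Leavitt path algebras.

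\section{Principal groupoids and their algebras}
Throughout, $\Bbbk$ is a field of characteristic zero and compact spaces are Hausdorff. If $R$ is a commutative ring, then $C(X,R)$ denotes the locally constant functions $X\to R$, and $C_c(X,R)$ those with compact support.

\subsection{Groupoid algebras}
Our terminology for ample groupoids is that of~\cite{St14}. In particular, an essential equivalence between \'etale groupoids makes them Morita equivalent. An ample groupoid $\G$ is \emph{principal} if $(\ran,\dom)$ is injective. It is then Hausdorff, and so $R\G=C_c(\G,R)$ under convolution.

Suppose that $\G$ is principal and that $X=\G\skel0$ is compact. The \emph{diagonal} of $R\G$ is $C(X,R)$. For $f$ in the diagonal put $\Delta f(g)=f(\dom(g))-f(\ran(g))$, so that
\[(af-fa)(g)=a(g)\Delta f(g).\]
This formula shows that the diagonal is its own centralizer, for every $R$. Write $A=\Bbbk\G$ and $D=C(X,\Bbbk)$. Convolution makes $\widehat A=C(\G,\Bbbk)$ an $A$-bimodule containing $A$.

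\begin{Lemma}\label{l:multiplier}
Every $D$-bimodule map $\theta\colon A\to\widehat A$ is pointwise multiplication by a locally constant function.
\end{Lemma}
\begin{proof}
Suppose that $a(g)=0$. The compact set $(\ran,\dom)(\supp a)$ does not contain $(\ran(g),\dom(g))$. Hence $\chi_Va\chi_W=0$ for some clopen neighborhoods $V$ of $\ran(g)$ and $W$ of $\dom(g)$, and so $\theta(a)(g)=0$. It follows that there is a function $c$ with $\theta(a)(g)=c(g)a(g)$ for all $a$ and $g$. On a compact open set $U$ it agrees with $\theta(\chi_U)$.
\end{proof}

A \emph{cocycle} will always mean a locally constant homomorphism from $\G$ to a group. A cocycle $c\colon\G\to(\Bbbk,+)$ defines a derivation $\delta_c$ of $A$ by $\delta_c(a)(g)=c(g)a(g)$.

\subsection{Polycyclic groups and subshifts}
We refer to~\cite{Segal,Brown} for the following facts. A polycyclic group satisfies the maximum condition on subgroups, and a subgroup has finite index exactly when it has the same Hirsch length $h$. A group is \emph{poly-$\Z$} if it has a finite subnormal series with infinite cyclic factors; subgroups inherit this property. A poly-$\Z$ group $\Lambda$ is a Poincar\'e duality group of dimension $d=h(\Lambda)$. It is \emph{orientable} if $H_d(\Lambda,\Z)\neq0$. In this case cap product with the fundamental class is an isomorphism $H^i(\Lambda,M)\to H_{d-i}(\Lambda,M)$ for each $\Lambda$-module $M$.

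Let $\Lambda$ be an orientable poly-$\Z$ group. Put $\Lambda_0=\Lambda$ and let $\Lambda_{i+1}$ be the common kernel of all homomorphisms $\Lambda_i\to\Z$. This is a characteristic series with free abelian factors of finite rank, and it reaches $1$. Each $\Lambda_i$ is orientable, since the Lyndon--Hochschild--Serre spectral sequence gives $H_d(\Lambda,\Z)\cong H_{d-n}(\Lambda/\Lambda_i,H_n(\Lambda_i,\Z))$ with $n=h(\Lambda_i)$.

The next lemma is surely known.

\begin{Lemma}\label{l:codim}
Let $\Gamma$ be polycyclic and let $Z\leq\Gamma$ with $h(Z)=h(\Gamma)-1$. Then there are a normal subgroup $\Gamma'$ of finite index and a surjection $\varphi\colon\Gamma'\to\Z$ with kernel $Z\cap\Gamma'$.
\end{Lemma}
\begin{proof}
We first find, by induction on $h(\Gamma)$, a subgroup $\Gamma_1$ of finite index and a surjection $\varphi\colon\Gamma_1\to\Z$ that kills $Z\cap\Gamma_1$. Among the nontrivial free abelian subgroups whose normalizer has finite index, choose $L$ of least rank. Passing to the normalizer, we may assume that $L$ is normal. If $L\cap Z$ has finite index in $L$, then apply the inductive hypothesis to $ZL/L\leq\Gamma/L$. Otherwise $ZL$ has finite index. It normalizes $L\cap Z$, so $L\cap Z=1$ by the choice of $L$, and therefore $L\cong\Z$. Take $\Gamma_1=C_Z(L)\times L$ and project to $L$.

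Now $Z\cap\Gamma_1$ has finite index in $\ker\varphi$, so it contains a characteristic subgroup $K$ of $\ker\varphi$ of finite index. Choose $t$ with $\varphi(t)=1$. Let $\Gamma'$ be the normal core of $K\langle t\rangle$ in $\Gamma$, and rescale $\varphi|_{\Gamma'}$.
\end{proof}

A \emph{$\Lambda$-subshift} is a nonempty compact $\Lambda$-space $Y$ with a finite clopen partition whose translates separate points. Free minimal subshifts exist over every countable group~\cite{GJS}. The groupoid $\Lambda\ltimes Y$ has arrows $(\lambda,y)\colon y\to\lambda y$, and it is principal when the action is free. Its algebra is the skew group ring
\[R(\Lambda\ltimes Y)=\bigoplus_{\lambda\in\Lambda}C(Y,R)u_\lambda,\qquad u_\lambda fu_\lambda\inv=\lambda f,\]
where $(\lambda f)(y)=f(\lambda\inv y)$. This is a finitely generated $R$-algebra if $\Lambda$ is finitely generated.

\subsection{Morita equivalence and Hochschild theory}\label{ss:morita}
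Let $A,B$ be unital $\Bbbk$-algebras. An \emph{equivalence bimodule} is a finitely generated projective generator $E$ of right $B$-modules together with a $\Bbbk$-algebra isomorphism $A\cong\End_B(E)$. We use the same term over other base rings.

Derivations are $\Bbbk$-linear. If $\delta'$ is a derivation of $B$, then a \emph{$\delta'$-connection} on $E$ is a linear map $\nabla$ with $\nabla(vb)=\nabla(v)b+v\delta'(b)$. Connections exist by projectivity, and they are unique up to adding an element of $A$. Each one determines a derivation $\delta=[\nabla,-]$ of $A$, and
\begin{equation}\label{eq:connection}
\nabla(avb)=\delta(a)vb+a\nabla(v)b+av\delta'(b).
\end{equation}
The correspondence $[\delta]\leftrightarrow[\delta']$ is the Morita isomorphism $HH^1(A)\cong HH^1(B)$ between the spaces of derivations modulo inner ones. These isomorphisms respect tensor products of bimodules. For a full idempotent $e\in A$, the isomorphism $HH^1(A)\to HH^1(eAe)$ is given by $\delta\mapsto e\delta(-)e$.

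The \emph{cap product} with $[\delta]$ is the map $HH_n(A)\to HH_{n-1}(A)$ induced by
\[\iota_\delta(a_0\otimes\cdots\otimes a_n)=a_0\delta(a_1)\otimes a_2\otimes\cdots\otimes a_n.\]
Up to sign, it is the action of $\operatorname{Ext}_{A^e}(A,A)$ on $\operatorname{Tor}^{A^e}(A,A)$. The Morita isomorphisms in Hochschild homology and cohomology preserve it~\cite{AK}.

\section{Derivations}
In this section $\G$ is a principal ample groupoid with compact unit space $X$, and $A$, $\widehat A$, $D$ are as above. For $\xi\in\widehat A$ and $a\in A$, put $\ad\xi(a)=\xi a-a\xi$.

\begin{Prop}\label{p:decomposition}
Every derivation $\delta$ of $A$ is uniquely of the form $\delta_c+\ad\xi$, where $c\colon\G\to\Bbbk$ is a cocycle and $\xi\in\widehat A$ vanishes on $X$.
\end{Prop}
\begin{proof}
For $f,f'\in D$, expanding $\delta(ff')=\delta(f'f)$ gives
\[\delta(f)(g)\Delta f'(g)=\delta(f')(g)\Delta f(g).\]
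If $g\notin X$, then $\Delta f(g)\neq0$ for some $f$, and $\xi(g)=\delta(f)(g)/\Delta f(g)$ is independent of the choice of $f$. Put $\xi=0$ on the clopen set $X$. Then $\xi$ is locally constant. If $f$ is idempotent and $x\in X$, then $\delta(f)(x)=2f(x)\delta(f)(x)$, whence $\delta(f)(x)=0$. Thus $\delta=\ad\xi$ on $D$, and no other function vanishing on $X$ has this property.

The derivation $\delta-\ad\xi\colon A\to\widehat A$ kills $D$. By Lemma~\ref{l:multiplier} it is multiplication by a locally constant function $c$. The Leibniz rule, applied to characteristic functions of compact open bisections, says that $c$ is a cocycle.
\end{proof}

Let $\mathcal K(\G)\subseteq HH^1(A)$ consist of the classes of the $\delta_c$. Let $\mathcal P(\G)$ consist of the classes of those derivations of $A$ that have the form $\ad\xi$ with $\xi\in\widehat A$. The two components of an inner derivation $\ad a$ are $\ad(a|_X)$ and $\ad(a-a|_X)$, which are both inner. Therefore
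\begin{equation}\label{eq:split}
HH^1(A)=\mathcal K(\G)\oplus\mathcal P(\G),
\end{equation}
and $[\delta_c+\ad\xi]\in\mathcal K(\G)$ exactly when $\xi$ has compact support.

If $U\subseteq X$ is clopen and $\chi_U$ is a full idempotent, then passing to the corner $\chi_UA\chi_U=\Bbbk(\G|_U)$ just restricts $c$ and $\xi$. So the Morita isomorphism maps each summand of \eqref{eq:split} into, and hence onto, the corresponding summand for $\G|_U$.

\subsection{Cap products}
Let $\G\skel n$ be the space of composable $n$-tuples. The spaces $C_c(\G\skel n,\Bbbk)$ form the complex that computes groupoid homology; its differential is the alternating sum of the pushforwards along the face maps. Define $\mu\colon\widehat A\otimes A^{\otimes n}\to C_c(\G\skel n,\Bbbk)$ by
\[\mu(a_0\otimes\cdots\otimes a_n)(g_1,\ldots,g_n)=a_0((g_1\cdots g_n)\inv)a_1(g_1)\cdots a_n(g_n),\]
with $\mu(a_0)=a_0|_X$ if $n=0$. The support is compact even when that of $a_0$ is not. By the convolution formula, $\mu$ commutes with each face map. Thus $\mu$ is a chain map on the Hochschild complex with coefficients in $\widehat A$. For the first assertion below, compare~\cite{ACM}.

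\begin{Prop}\label{p:cap}
The restriction of $\mu$ to the Hochschild complex of $A$ is a quasi-isomorphism. Cap product with any element of $\mathcal P(\G)$ is zero on $HH_*(A)$.
\end{Prop}
\begin{proof}
Identify $A^{\otimes(n+1)}$ with $C_c(\G^{n+1},\Bbbk)$. A finite clopen partition $P$ of $X$ spans a separable subalgebra of $A$. The quotient map to the Hochschild complex relative to this subalgebra is a quasi-isomorphism~\cite[Theorem~1.2.13]{Loday}. This map restricts functions to the clopen set of tuples $(g_0,\ldots,g_n)$ for which $\dom(g_i)$ and $\ran(g_{i+1})$ share a block of $P$, with indices modulo $n+1$. The direct limit over $P$ is restriction to the cyclically composable tuples, which is therefore a quasi-isomorphism. As $\G$ is principal, such a tuple has $g_0=(g_1\cdots g_n)\inv$. So the limit map is $\mu$.

Let $\delta=\ad\xi$ and put $s(a_0\otimes\cdots\otimes a_n)=a_0\xi\otimes a_1\otimes\cdots\otimes a_n$. If $\partial$ is the Hochschild boundary, then $\iota_\delta=\partial s-s\partial$. Hence, for a Hochschild cycle $z$ of $A$, the chain $\mu(\iota_\delta z)$ is the boundary of $\mu(sz)$. By the first assertion, $\iota_\delta z$ is zero in $HH_*(A)$.
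\end{proof}

\begin{Prop}\label{p:duality}
Let $N\neq1$ be an orientable poly-$\Z$ group acting freely on a compact totally disconnected space $Y$. If cap product with $\eta\in\mathcal K(N\ltimes Y)$ is zero, then $\eta=0$.
\end{Prop}
\begin{proof}
Write $\eta=[\delta_c]$. The homology complex of $N\ltimes Y$ is the bar complex of $N$ with coefficients in the right module $C(Y,\Bbbk)$, and $\lambda\mapsto c(\lambda,-)$ is a $1$-cocycle with values in that module. Let $z=\sum m_{\boldsymbol\lambda}[\lambda_1|\cdots|\lambda_d]$ represent the fundamental class of $N$. Then
\[\omega=\sum m_{\boldsymbol\lambda}\,u_{\lambda_1\cdots\lambda_d}\inv\otimes u_{\lambda_1}\otimes\cdots\otimes u_{\lambda_d}\]
is a Hochschild cycle, and
\[\mu(\iota_{\delta_c}\omega)=\sum m_{\boldsymbol\lambda}\,c(\lambda_1,-)\otimes[\lambda_2|\cdots|\lambda_d].\]
Up to sign, this is the cap product of $c$ with $z$. It is a boundary by hypothesis, so $c$ is a coboundary by Poincar\'e duality. Thus $c(\lambda,y)=f(\lambda y)-f(y)$ for some $f\in C(Y,\Bbbk)$, and $\delta_c=\ad f$.
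\end{proof}

\subsection{Derivations over polycyclic subshifts}
The following proposition is where polycyclicity is used most heavily.

\begin{Prop}\label{p:asymptotic}
Let $\Lambda$ be an orientable poly-$\Z$ group and $Y$ a free minimal $\Lambda$-subshift. Let $(U_g)_{g\in\Lambda}$ be clopen subsets of $Y$. Say that $g$ \emph{respects} a partition of $Y$ if $y$ and $gy$ share a block for all $y\in U_g$. Suppose that:
\begin{enumerate}
\item for each $\lambda\in\Lambda$, one has $U_{\lambda g\lambda\inv}=\lambda U_g$ for all but finitely many $g$;
\item each finite clopen partition is respected by all but finitely many $g$.
\end{enumerate}
Then $U_g=\emptyset$ for all but finitely many $g$.
\end{Prop}
\begin{proof}
By freeness and compactness, each $w\neq1$ has a finite clopen partition in which $y$ and $wy$ never share a block. We say that such a partition \emph{detects} $w$.

Fix a finite symmetric generating set of $\Lambda$ and a finite clopen partition whose translates separate points. These give finitely many exceptions to (1) and (2). If the conjugacy class of $g$ contains no exception and $y\in U_g$, then $\lambda y$ and $\lambda gy$ share a block for every $\lambda$. This forces $gy=y$, so $g=1$. Hence, if the conclusion fails, then a single conjugacy class $\mathcal C$ contains infinitely many $g$ with $U_g\neq\emptyset$. Let $g\in\mathcal C$, let $Z$ be its centralizer and put $d=h(\Lambda)$. Since $\mathcal C$ is infinite, $h(Z)<d$.

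\emph{Case 1: $h(Z)\leq d-2$.} Let $\Lambda$ act on $\prod_{\mathcal C}C(Y,\mathbb F_2)$ by translating functions and conjugating indices. The submodule $M=\bigoplus_{\mathcal C}C(Y,\mathbb F_2)$ is induced from $Z$. By duality and Shapiro's lemma,
\[H^1(\Lambda,M)\cong H_{d-1}(\Lambda,M)\cong H_{d-1}(Z,C(Y,\mathbb F_2))=0.\]
By (1), the family $(\chi_{U_{g'}})_{g'\in\mathcal C}$ is invariant modulo $M$. So, after changing finitely many of the sets, we may assume that $U_{\lambda g\lambda\inv}=\lambda U$ for all $\lambda$, where $U=U_g\neq\emptyset$. In particular, $gU=U$.

Choose a partition $P$ that detects $g$ and has $U$ as a union of blocks. By (2) and equivariance, there is a finite set $T$ such that $\lambda g\lambda\inv$ respects $\nu P$ whenever $\nu\inv\lambda\notin TZ$. We claim that there are $\lambda_1,\lambda_2,\ldots$ with $\lambda_i\inv\lambda_j\notin TZ$ for $i\neq j$, and with each $V_n=\lambda_1U\cap\cdots\cap\lambda_nU$ nonempty. Suppose that $\lambda_1,\ldots,\lambda_n$ have been found. By minimality, finitely many translates of $U$ cover $Y$. Hence finitely many right translates of $\{\lambda\mid\lambda U\cap V_n\neq\emptyset\}$ cover $\Lambda$. A group is not a finite union of cosets of subgroups of infinite index~\cite{Neumann}. So this set has an element $\lambda_{n+1}$ outside $\bigcup_{i\leq n}(\lambda_iTZ\cup\lambda_iZT\inv)$, which proves the claim.

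Put $V=\bigcap_nV_n\neq\emptyset$ and $w_i=\lambda_ig\lambda_i\inv$. Then $w_i$ preserves $\lambda_iU$ and respects $\lambda_jP$ for $j\neq i$, so $w_iV=V$. Each element of $\langle w_1,\ldots,w_{n-1}\rangle$ therefore keeps every point of $V$ in its block of $\lambda_nP$. But $\lambda_nP$ detects $w_n$. Thus the subgroups $\langle w_1,\ldots,w_n\rangle$ increase strictly, contradicting the maximum condition.

\emph{Case 2: $h(Z)=d-1$.} Take $\Lambda'$ and $\varphi$ from Lemma~\ref{l:codim}. The class $\mathcal C$ is a finite union of $\Lambda'$-orbits. Conjugating $g$, $Z$ and $\varphi$, we may assume that the orbit of $g$ carries infinitely many nonempty sets. Put $Z'=\ker\varphi$ and choose $t\in\Lambda'$ with $\varphi(t)=1$. The orbit consists of the distinct elements $g_n=t^ngt^{-n}$, all of which centralize $Z'$. Changing the sign of $\varphi$ if necessary, and replacing $g$ by some $g_n$, we may assume by (1) that $U_{g_n}=t^nU$ for all $n\geq0$, with $U\neq\emptyset$.

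Since $\Lambda$ is amenable and $Y$ is minimal, $Y$ has an invariant probability measure of full support. Conjugation by $g$ acts on $\Lambda'/Z'\cong\Z$ by a sign.

Suppose that the sign is $-1$. Then $s=g_1g\inv$ lies in $\Lambda'$, centralizes $Z'$ and has $\varphi(s)=2$. Also $gsg\inv=s\inv z$ with $z\in Z'$. Hence
\[g_{2n}=s^ngs^{-n}=w^ng,\qquad\text{where } w=s^2z\inv\neq1.\]
By Poincar\'e recurrence, $V=U\cap t^{2j}U\neq\emptyset$ for some $j\geq1$. Choose a partition detecting $w^j$. For large $n$ it is respected by $g_{2n}$ and $g_{2n+2j}$. If $y\in t^{2n}V$, then $g_{2n}y$ and $w^jg_{2n}y$ both lie in the block of $y$, a contradiction.

Suppose that the sign is $+1$. Then all the $g_n$ lie in $Z'g$, so they commute. They generate a group $L\cong\Z^r$ that is normalized by $t$. Applying (1) to generators of $L$ shows that $L$ preserves $t^nU$ for large $n$, and hence for all $n$. By Furstenberg's multiple recurrence theorem~\cite{Furstenberg}, there is $j\geq1$ with
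\[V=U\cap t^jU\cap\cdots\cap t^{(r-1)j}U\neq\emptyset.\]
Conjugation by $t^j$ is an element of $GL_r(\Z)$. By the Cayley--Hamilton theorem it maps $L_0=\langle g_0,g_j,\ldots,g_{(r-1)j}\rangle$ onto itself. Let $P$ detect $g$ and let $n$ be a large multiple of $j$. The elements $g_n,g_{n+j},\ldots,g_{n+(r-1)j}$ generate $L_0$. They preserve $t^nV$ and keep each of its points in its block of $P$. So $g\in L_0$ does the same, a contradiction.
\end{proof}

If $N$ is normal in $\Lambda$, then $\Lambda$ acts on $\Bbbk(N\ltimes Y)$ by conjugation, and hence on its Hochschild cohomology. The action of $N$ on $Y$ need not be minimal or expansive; invariance under $\Lambda$ will compensate for this.

\begin{Cor}\label{c:nophantom}
Let $\Lambda$ and $Y$ be as in Proposition~\ref{p:asymptotic} and let $N\trianglelefteq\Lambda$. Every finite dimensional $\Lambda$-invariant subspace of $HH^1(\Bbbk(N\ltimes Y))$ is contained in $\mathcal K(N\ltimes Y)$.
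\end{Cor}
\begin{proof}
Represent a basis by derivations $\delta_i=\delta_{c_i}+\ad\xi_i$ as in Proposition~\ref{p:decomposition}. For $g\in N$, let $U_g$ be the set of $y$ with $\xi_i(g,y)\neq0$ for some $i$. For $g\notin N$, put $U_g=\emptyset$.

Conjugation by $u_\lambda$ is induced by the automorphism $(g,y)\mapsto(\lambda g\lambda\inv,\lambda y)$ of $N\ltimes Y$. By invariance, it carries each $\xi_i$ to a linear combination of the $\xi_j$ plus a compactly supported function. Using this for $\lambda$ and $\lambda\inv$ gives condition (1) of Proposition~\ref{p:asymptotic}. Condition (2) holds because $\delta_i(\chi_W)$, which is the pointwise product of $\xi_i$ and $\Delta\chi_W$, has compact support for each clopen set $W$. So every $\xi_i$ has compact support.
\end{proof}

\section{Algebraicity of connections}
In this section $\G$ and $\Hh$ are principal ample groupoids with compact unit spaces. An equivalence $\Bbbk\G$-$\Bbbk\Hh$-bimodule $E$ is \emph{defined over} a subring $R\subseteq\Bbbk$ if $E=\Bbbk\otimes_RE_R$ for an equivalence $R\G$-$R\Hh$-bimodule $E_R$. This remains true when $R$ is enlarged. As $E_R$ is flat over $R$, we regard it as a subset of $E$.

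\begin{Thm}\label{t:algebraic}
Suppose that $E$ is defined over a finitely generated subring of $\Bbbk$. Let $\psi\colon\Hh\to\Z$ be a cocycle, and let $\nabla$ be a $\delta_\psi$-connection on $E$ that commutes with the diagonal of $\Bbbk\G$. Then each $v\in E$ is killed by a nonzero polynomial in $\nabla$.
\end{Thm}
\begin{proof}
The derivation $[\nabla,-]$ of $\Bbbk\G$ kills the diagonal. By Proposition~\ref{p:decomposition} it is $\delta_c$ for a cocycle $c\colon\G\to\Bbbk$. Realize $E_R$ as a direct summand of the left module $(R\G)^m$, so that elements of $E$ become functions $\G\to\Bbbk^m$. By \eqref{eq:connection}, $\nabla-\delta_c\colon E\to(\Bbbk\G)^m$ is $\Bbbk\G$-linear. Hence
\begin{equation}\label{eq:local}
\nabla(w)=\delta_c(w)+wT\qquad(w\in E)
\end{equation}
for some $T\in M_m(\Bbbk\G)$.

Enlarge $R$ so that $v\in E_R$, so that $T\in M_m(R\G)$, and so that $c$ is $R$-valued on $\supp v\cup\supp T$. Arrange also that $\nabla$ maps a finite generating set of the right $R\Hh$-module $E_R$ into $E_R$. Then $\nabla(E_R)\subseteq E_R$. By the primitive element theorem, we may further assume that $R=S[1/f]$, where $S=\Z[t_1,\ldots,t_r][\alpha]$ is free over the polynomial ring $\Z[t_1,\ldots,t_r]$ on finitely many powers of $\alpha$, and $0\neq f\in\Z[t_1,\ldots,t_r]$. Replace $f$ by a power so that $fv$, $fT$ and the restriction of $fc$ to $\supp v\cup\supp T$ have all their entries in $S$.

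For $x\in S$, let $|x|$ be the sum of the absolute values of its coordinates in the monomial $\Z$-basis. Then $|xy|\leq K_0|x||y|$ for a constant $K_0$. For $w\in(S\G)^m$, let $\|w\|$ be the largest size of an entry of a value of $w$. Put $w_n=f^{n+1}\nabla^nv$.

\emph{An upper bound.} By \eqref{eq:local}, $w_n=\sum_jw_{n,j}$, where $w_{0,0}=fv$, $w_{0,j}=0$ for $j\neq0$, and
\[w_{n+1,j}=f\delta_c(w_{n,j})+w_{n,j-1}(fT).\]
The function $w_{n,j}$ is supported in $(\supp v)(\supp T)^j$. On that set $fc$ is a sum of $j+1$ elements from a fixed finite subset of $S$. Also, $\supp T$ meets the fibers of $\dom$ in sets of bounded size. So $w_{n,j}\in(S\G)^m$, and there is a constant $K\geq\|fv\|$ with
\[\|w_{n+1,j}\|\leq K\bigl((j+1)\|w_{n,j}\|+\|w_{n,j-1}\|\bigr).\]
Comparison with the recursion for Stirling numbers of the second kind gives $\|w_n\|\leq K^{n+1}b_{n+1}$, where $b_n$ is the $n$th Bell number. The series $\sum b_nz^n/n!=\exp(e^z-1)$ is entire, and so
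\begin{equation}\label{eq:upper}
\lim_{n\to\infty}\left(\|w_n\|/n!\right)^{1/n}=0.
\end{equation}

\emph{A lower bound.} Let $p$ be a prime. Since $\psi$ is integer valued, $\delta_\psi^p\equiv\delta_\psi\pmod p$. By the Leibniz rule, $\nabla^p-\nabla$ induces an $R\Hh$-linear endomorphism of $E_R/pE_R$, that is, an element of $(R/pR)\G$. This element centralizes the diagonal, so it belongs to the diagonal. Thus there is $\beta_p\in C(\G\skel0,R)$ with
\[(\nabla^p-\nabla-\beta_p)E_R\subseteq pE_R.\]
Let $q=\lfloor n/p\rfloor$. The operator $(\nabla^p-\nabla-\beta_p)^q\nabla^{n-pq}$ maps $E_R$ into $p^qE_R$. It is a monic polynomial of degree $n$ in $\nabla$ with coefficients in the diagonal.

Call $n$ \emph{new} if there is an arrow $g$ with $(\nabla^nv)(g)\neq0$ and $(\nabla^iv)(g)=0$ for all $i<n$. For such $n$ and $g$, apply the operator above to $v$ and evaluate at $g$. This gives $w_n(g)\in p^qR^m$. Call $p$ \emph{good} if it does not divide $f$ in $\Z[t_1,\ldots,t_r]$; all but finitely many primes are good. For good $p$, the element $f$ is not a zero divisor modulo $p^qS$, and so $S\cap p^qR=p^qS$. Thus $w_n(g)$ is a nonzero element of $S^m$ divisible by $\prod_{p\text{ good}}p^{\lfloor n/p\rfloor}$.

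The exponent of $p$ in $n!$ is at most $\lfloor n/p\rfloor+n/(p(p-1))$, and the series $\sum_p\log p/(p(p-1))$ converges. Hence there is a constant $K_1$ such that
\[\|w_n\|\geq\prod_{p\text{ good}}p^{\lfloor n/p\rfloor}\geq n!/K_1^n\]
for every new $n$.

By \eqref{eq:upper}, only finitely many $n$ are new. So all the $\nabla^nv$ are supported in one compact open set $\Omega$. The sets $\Omega_x=\Omega\cap\ran\inv(x)$, for $x\in\G\skel0$, are finite and of bounded size. By \eqref{eq:local}, the restriction of $\nabla^{n+1}v$ to $\Omega_x$ is obtained from that of $\nabla^nv$ by a matrix $M_x$ that does not depend on $n$. Since $T$ and $c|_\Omega$ take finitely many values, only finitely many matrices $M_x$ occur. The product of their characteristic polynomials, evaluated at $\nabla$, kills $v$.
\end{proof}

For subshifts, the hypothesis on $E$ is automatic.

\begin{Prop}\label{p:model}
Let $\Hh=\Lambda\ltimes Y$, where $\Lambda$ is finitely generated and $Y$ is a free minimal subshift. Let $E$ be an equivalence $\Bbbk\G$-$\Bbbk\Hh$-bimodule, generated over $\Bbbk\Hh$ by $v_1,\ldots,v_m$. Then $E$ is defined over a finitely generated subring $R$, with $E_R=\sum_iv_iR\Hh$.
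\end{Prop}
\begin{proof}
Identify $E$ with $e(\Bbbk\Hh)^m$, where $e$ is a full idempotent matrix with columns $v_i$. Then $\Bbbk\G=eM_m(\Bbbk\Hh)e$. Choose $R$ so that $e\in M_m(R\Hh)$ and $1=\sum x_iey_i$ in $M_m(R\Hh)$. Put $A_R=eM_m(R\Hh)e$. As an $R$-algebra, $A_R$ is generated by the elements $ex_ie$, $ey_ie$ and $ey_isx_je$, where $s$ runs over a finite generating set of the ring $M_m(\Z\Hh)$. This stays true when $R$ is enlarged, so we may assume that $A_R\subseteq R\G$. It remains to prove equality.

The inclusion becomes an isomorphism after tensoring with $\Bbbk$, so $R\G/A_R$ is a torsion $R$-module. Let $0\neq r\in R$ and put $\bar R=R/rR$. Every nonzero ideal $J$ of $\bar R\Hh$ contains a nonzero scalar. Indeed, $J$ contains some $b$ with $b(y)\neq0$ at a unit $y$. Then $\chi_Wb\chi_W=b(y)\chi_W$ for a small clopen neighborhood $W$ of $y$, and minimality gives $b(y)1\in J$.

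The ideals of $A_R/rA_R$ are the $eM_m(J)e$. Hence each nonzero one contains $se$ for some nonzero $s\in\bar R$, and $se$ maps to $s1\neq0$ in $\bar R\G$. So $A_R/rA_R\to\bar R\G$ is injective, that is, $A_R\cap rR\G=rA_R$. Thus $R\G/A_R$ is also torsion-free, and it vanishes.
\end{proof}

\section{The rigidity theorem}
Fix an orientable poly-$\Z$ group $\Lambda$ and a free minimal $\Lambda$-subshift $Y$. Put $\Hh=\Lambda\ltimes Y$ and $B=\Bbbk\Hh$. Until Theorem~\ref{t:main}, let $\G$ be a principal ample groupoid with compact unit space $X$, let $A=\Bbbk\G$ with diagonal $D$, and let $E$ be an equivalence $A$-$B$-bimodule.

Let $N\trianglelefteq\Lambda$ and $Q=\Lambda/N$. The algebra $B$ is strongly $Q$-graded, with identity component $B_N=\Bbbk(N\ltimes Y)$. By Dade's theorem~\cite{Dade}, $M\mapsto M_1$ is an equivalence from graded $B$-modules to $B_N$-modules, with inverse $-\otimes_{B_N}B$. Call a $Q$-grading of the right $B$-module $E$ \emph{diagonal} if $DE_q\subseteq E_q$ for all $q\in Q$. Our aim is to find a diagonal $\Lambda$-grading.

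Suppose that a diagonal $Q$-grading is given. Then $A=\End_B(E)$ is $Q$-graded, with $D\subseteq A_1$. Applying Lemma~\ref{l:multiplier} to the projections $A\to A_q$, we obtain a cocycle $\kappa\colon\G\to Q$ with $A_q=C_c(\kappa\inv(q),\Bbbk)$. By Dade's theorem, each $E_q$ is a finitely generated projective $B_N$-module and $\Hom_{B_N}(E_q,E_{q'})=A_{q'q\inv}$. For a finite set $F\subseteq Q$, put $E_F=\bigoplus_{q\in F}E_q$. Then $\End_{B_N}(E_F)=\Bbbk\G_F$, where
\[\G_F=\{(g,q)\in\G\times F\mid\kappa(g)q\in F\}\]
and $(g,q)$ is an arrow from $(\dom(g),q)$ to $(\ran(g),\kappa(g)q)$. This groupoid is principal and ample, with compact unit space $X\times F$.

Call $F$ \emph{large} if $E_F$ is a generator, and so an equivalence $\Bbbk\G_F$-$B_N$-bimodule. Large sets exist. Indeed, $B_N$ is a direct summand of some $E^n$ as a $B_N$-module, and being cyclic it lies in some $E_F^n$.

\begin{Lemma}\label{l:invariant}
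Transport the decomposition $\mathcal K(\G_F)\oplus\mathcal P(\G_F)$ along $E_F$ to a decomposition $HH^1(B_N)=\mathcal K_E\oplus\mathcal P_E$. The summands do not depend on the large set $F$, and they are $\Lambda$-invariant.
\end{Lemma}
\begin{proof}
If $F\subseteq F'$ are large, then $E_F$ is cut out of $E_{F'}$ by the full diagonal idempotent $\chi_{X\times F}$. So independence follows from the remarks after \eqref{eq:split}.

Let $\lambda\in\Lambda$ have image $\bar\lambda\in Q$. Identify $\G_F$ with $\G_{F\bar\lambda}$ via $(g,q)\mapsto(g,q\bar\lambda)$. The bijection $\rho\colon E_F\to E_{F\bar\lambda}$ given by $\rho(v)=vu_\lambda$ satisfies $\rho(avb)=a\rho(v)u_\lambda\inv bu_\lambda$. So conjugation by $u_\lambda\inv$ carries the decomposition defined by $F$ to the one defined by $F\bar\lambda$. These are the same.
\end{proof}

\begin{Prop}\label{p:grading}
The bimodule $E$ has a diagonal $\Lambda$-grading.
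\end{Prop}
\begin{proof}
We construct a diagonal $\Lambda/\Lambda_i$-grading by induction on $i$, the case $i=0$ being trivial. Suppose that $N=\Lambda_i\neq1$ and that a diagonal $\Lambda/N$-grading is given. Apply Proposition~\ref{p:model} to homogeneous generators of $E$. Then $E_R$ is graded, and the discussion above applies over $R$ with the same cocycle $\kappa$. Hence there is a large set $F$, containing $1$, such that $E_F$ is defined over $R$.

View each $\psi\in\Hom(N,\Bbbk)$ as a cocycle on $N\ltimes Y$. The classes $[\delta_\psi]$ form a finite dimensional $\Lambda$-invariant subspace $\Psi$ of $HH^1(B_N)$. Let $\Psi'$ be its projection to $\mathcal P_E$. By Lemma~\ref{l:invariant}, $\Psi'$ is $\Lambda$-invariant, so $\Psi'\subseteq\mathcal K(N\ltimes Y)$ by Corollary~\ref{c:nophantom}. On the other hand, cap product with any element of $\Psi'$ is zero. This follows from Proposition~\ref{p:cap} for $\G_F$ and the Morita invariance of cap products. Proposition~\ref{p:duality} now gives $\Psi'=0$. Thus $\Psi\subseteq\mathcal K_E$. By \S\ref{ss:morita}, this means that for each $\psi$ there is a $\delta_\psi$-connection on $E_F$ commuting with the diagonal $D_F$ of $\Bbbk\G_F$.

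Let $(\psi_1,\ldots,\psi_r)\colon N\to\Z^r$ be onto with kernel $\Lambda_{i+1}$. Suppose that $E_F$ has a $\Z^{j-1}$-grading, with $D_F$-invariant components, that is compatible with the grading of $B_N$ by $(\psi_1,\ldots,\psi_{j-1})$. Take a $\delta_{\psi_j}$-connection commuting with $D_F$, and let $\nabla$ be its degree preserving part. Since $\delta_{\psi_j}$ preserves degrees, $\nabla$ is again a $\delta_{\psi_j}$-connection commuting with $D_F$.

By Theorem~\ref{t:algebraic}, $E_F$ is the direct sum of its primary components $E^\sigma$ with respect to $\nabla$. Here $\sigma$ runs over the monic irreducible polynomials in $\Bbbk[z]$. Each $E^\sigma$ is $\Z^{j-1}$-graded and $D_F$-invariant. The group $\Z$ acts on these polynomials by $(n\cdot\sigma)(z)=\sigma(z-n)$, and the action is free because $\Bbbk$ has characteristic zero. So we can assign an integer $\ell(\sigma)$ to each $\sigma$ in such a way that $\ell(n\cdot\sigma)=\ell(\sigma)+n$. If $b\in B_N$ has $\psi_j$-degree $n$, then $(\nabla-n)(vb)=\nabla(v)b$, and hence $E^\sigma b\subseteq E^{n\cdot\sigma}$. Giving $E^\sigma$ the degree $\ell(\sigma)$ therefore refines our grading to a $\Z^j$-grading of the same kind.

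After $r$ steps, $E_F$ is an $N/\Lambda_{i+1}$-graded $B_N$-module with $D_F$-invariant components. The summand $E_1$ is cut out by an idempotent of $D_F$, so it inherits such a grading. The induced $\Lambda/\Lambda_{i+1}$-grading on $E\cong E_1\otimes_{B_N}B$ is diagonal, because $D$ acts on the first factor.
\end{proof}

\begin{Rmk}
Proposition~\ref{p:grading} fails for finitely generated metabelian groups in general. Let $\Z/2\wr\Z$ act on $(\Z/2)^\Z\times Y_0$, where $Y_0$ is an infinite minimal $\Z$-subshift. This is a free minimal subshift, with algebra $B=\bigl(\bigotimes_\Z M_2(\Bbbk)\otimes C(Y_0,\Bbbk)\bigr)\rtimes\Z$. Conjugating each matrix factor by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ gives an automorphism $\alpha$ for which $\alpha(D)$ contains every lamp generator. If $\alpha(D)$ preserved a grading of the right module $B$ by the group, then its elements would involve only finitely many $u_\lambda$ in total.
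\end{Rmk}

\begin{Prop}\label{p:geometric}
There are a local homeomorphism $\pi\colon X\to Y$ and a cocycle $\kappa\colon\G\to\Lambda$ such that $\Phi(g)=(\kappa(g),\pi(\dom(g)))$ is an essential equivalence $\G\to\Hh$. Moreover, $X$ has a clopen partition $W_1,\ldots,W_m$ such that $\pi$ is injective on each block and $E\cong\bigoplus_i\chi_{\pi(W_i)}B$ as a right $B$-module.
\end{Prop}
\begin{proof}
Take a diagonal $\Lambda$-grading, with cocycle $\kappa$, and put $C=C(Y,\Bbbk)$. Then $E_1$ is a finitely generated projective $C$-module and $A_1=\End_C(E_1)$. Multiplication by $f\in C$ is central in $A_1$, so it belongs to $D$. By Stone duality there is a continuous map $\pi\colon X\to Y$ with $vf=(f\circ\pi)v$ for all $v\in E_1$.

The $C$-module $D$ is a direct summand of $A_1$, so it is finitely generated and projective. Choose a clopen partition $W_1,\ldots,W_m$ of $X$ whose characteristic functions generate $D$ over $C$. Each map $C\to C(W_i,\Bbbk)$ is then a split surjection of $C$-modules. Hence $\pi$ maps $W_i$ homeomorphically onto a clopen set, and $\pi$ is a local homeomorphism.

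Let $a\in A_\lambda$ and $v\in E_1$, and write $av=wu_\lambda$ with $w\in E_1$. Then
\[a(f\circ\pi)v=wu_\lambda f=w(\lambda f)u_\lambda=((\lambda f)\circ\pi)av.\]
As $E_1$ generates $E$, we get $a(f\circ\pi)=((\lambda f)\circ\pi)a$. This says that $\pi(\ran(g))=\kappa(g)\pi(\dom(g))$ for all $g$. So $\Phi$ is a continuous functor.

Suppose that $x\in W_i$, $x'\in W_j$ and $\pi(x')=\lambda\pi(x)$. The projective $C$-modules $\chi_{W_i}E_1$ and $\chi_{W_j}E_\lambda$ have supports $\pi(W_i)$ and $\lambda\inv\pi(W_j)$. Both are thus free of positive rank near $\pi(x)$. So some $C$-linear map from the first to the second is nonzero on every neighborhood of $\pi(x)$. This map is an element $a\in\chi_{W_j}A_\lambda\chi_{W_i}$, and $x$ belongs to the closed set $\dom(\supp a)$. We obtain an arrow $g$ with $\dom(g)=x$, $\kappa(g)=\lambda$ and $\ran(g)\in W_j$. Then $\ran(g)=x'$, as $\pi$ is injective on $W_j$. This arrow is unique because $\G$ is principal.

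Thus $\Phi$ induces a continuous bijection from $\G$ to the pullback of $\Hh$ along $\pi$. It is a homeomorphism, since it commutes with the domain maps and both groupoids are \'etale. Finally, $\pi$ is open and $\pi(X)$ meets every orbit by minimality. So $\Phi$ is an essential equivalence.

An arrow of $\kappa\inv(1)$ with both ends in $W_i$ is a unit, so $\End_C(\chi_{W_i}E_1)=C(W_i,\Bbbk)$. Hence $\chi_{W_i}E_1$ has rank one on its support, and it is isomorphic to $\chi_{\pi(W_i)}C$. Tensoring with $B$ gives the last assertion.
\end{proof}

\begin{Thm}\label{t:main}
Let $\Bbbk$ be a field of characteristic zero, $\Lambda$ an orientable poly-$\Z$ group and $Y$ a free minimal $\Lambda$-subshift. Let $\G$ be any principal ample groupoid.
\begin{enumerate}
\item The rings $\Bbbk\G$ and $\Bbbk(\Lambda\ltimes Y)$ are Morita equivalent if and only if the groupoids $\G$ and $\Lambda\ltimes Y$ are Morita equivalent.
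\item The rings $\Bbbk\G$ and $\Bbbk(\Lambda\ltimes Y)$ are isomorphic if and only if the topological groupoids $\G$ and $\Lambda\ltimes Y$ are isomorphic.
\end{enumerate}
\end{Thm}
\begin{proof}
The ``if'' part of (1) is~\cite[Corollary~3.5]{St14}, and that of (2) is clear.

Suppose that $\Bbbk\G$ is Morita equivalent to $B$. Its category of unitary modules then has a finitely generated generator. By~\cite[Proposition~2.1]{St14}, this generator is a quotient of $(\chi_X\Bbbk\G)^n$ for some compact open $X\subseteq\G\skel0$. So $\chi_X$ is a full idempotent and $X$ meets every orbit. Replacing $\G$ by the Morita equivalent groupoid $\G|_X$, we may assume that $\G\skel0=X$.

The center of $B$ is $\Bbbk$. The center of $\Bbbk\G$ is therefore a field, and it lies between $\Bbbk$ and $C(X,\Bbbk)$, so it is $\Bbbk$ as well. The equivalence thus induces an automorphism of $\Bbbk$. Every automorphism of $\Bbbk$ extends coefficientwise to $\Bbbk\G$, so we may assume that the equivalence is $\Bbbk$-linear. It is then given by an equivalence bimodule, and Proposition~\ref{p:geometric} proves (1).

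Now suppose that $\Bbbk\G\cong B$. Then $\G\skel0$ is compact, and as before we may assume that the isomorphism is $\Bbbk$-linear. The case $\Lambda=1$ is trivial, so assume that $Y$ is a Cantor set. Apply Proposition~\ref{p:geometric} with $E=B$ and put $U_i=\pi(W_i)$. Then $\sum_i[\chi_{U_i}B]=[B]$ in $K_0(B)$.

We use two known results. First, poly-$\Z$ groups satisfy the $K$-theoretic Farrell--Jones conjecture with coefficients~\cite{BFL}, and the relative assembly map from finite to virtually cyclic subgroups is split injective~\cite{LS}. The ring $C(Y,\Bbbk)$ is a directed union of finite products of fields, so its negative $K$-groups vanish and its $K_0$ is $C(Y,\Z)$. As $\Lambda$ is torsion-free, it follows that the natural map $H_0(\Lambda,C(Y,\Z))\to K_0(B)$ is injective. Thus $\sum_i[\chi_{U_i}]=[1]$ in $H_0(\Lambda,C(Y,\Z))$.

Second, free Cantor actions of countably infinite elementary amenable groups are almost finite~\cite{KN}. In a minimal almost finite groupoid, two nonempty clopen sets with the same class in $H_0$ are the domain and range of a compact open bisection~\cite[Theorem~6.12]{Matui}. Apply this to the free minimal action of $\Lambda\times\Z/(m+1)$ on $Y\times\Z/(m+1)$, and to the sets $\bigcup_{i=1}^mU_i\times\{i\}$ and $Y\times\{0\}$. The restrictions of the action groupoid to these two sets are then isomorphic. The first is the pullback of $\Hh$ along $\pi$, which is $\G$. The second is $\Hh$.
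\end{proof}

In view of the equivalence between modules and sheaves~\cite[Theorem~3.4]{St14}, part (1) has the following consequence.

\begin{Cor}
With the notation of Theorem~\ref{t:main}, suppose that $\G$ and $\Lambda\ltimes Y$ have equivalent categories of sheaves of $\Bbbk$-vector spaces. Then they have equivalent classifying toposes, and $R\G$ is Morita equivalent to $R(\Lambda\ltimes Y)$ for every commutative ring $R$ with unit.
\end{Cor}

Two free actions are continuously orbit equivalent exactly when their groupoids are isomorphic~\cite{Li}. So the theorem can also be read as a statement about skew group rings.

\begin{Cor}
Let $\Bbbk$, $\Lambda$ and $Y$ be as in Theorem~\ref{t:main}. Let $\Gamma$ be any group acting freely on a compact totally disconnected space $X$. The rings $C(X,\Bbbk)\rtimes\Gamma$ and $C(Y,\Bbbk)\rtimes\Lambda$ are isomorphic if and only if the two actions are continuously orbit equivalent. If these rings are Morita equivalent, then $\Gamma$ is finitely generated and quasi-isometric to $\Lambda$.
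\end{Cor}
\begin{proof}
Only the last assertion needs proof. Take $\pi$ and $\kappa$ from Proposition~\ref{p:geometric}, and fix $x\in X$. The cocycle $\kappa$ is continuous. It is also proper, because $\Gamma\ltimes X$ is the pullback of $\Lambda\ltimes Y$ along $\pi$ and $X$ is compact. Together with the identity $\kappa(\gamma'\gamma,x)\kappa(\gamma,x)\inv=\kappa(\gamma',\gamma x)$, this shows that $\gamma\mapsto\kappa(\gamma,x)$ is a coarse embedding. Its image is $\{\lambda\mid\lambda\pi(x)\in\pi(X)\}$, which is syndetic by minimality. A group coarsely equivalent to a finitely generated group is finitely generated and quasi-isometric to it.
\end{proof}

\end{document}
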